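\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\FC}{\mathcal{C}^\dagger}
\newcommand{\T}{\mathcal{T}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\p}[1]{\bigskip \noindent \emph{#1}.}

\title{Lattice actions on surfaces and the fine curve graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every action of a lattice in a higher-rank simple Lie group by homeomorphisms on a closed surface of negative Euler characteristic has a finite orbit. Neither smoothness nor an invariant measure is assumed. This is a two-dimensional analogue of the theorem of Ghys and Burger--Monod for the circle. The main step is a description of the groups of torus homeomorphisms that act on the fine curve graph without hyperbolic elements.
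\end{abstract}

\maketitle

\section{Introduction}

Write $S_g$ for a closed orientable surface of genus $g$. The fine curve graph $\FC(S_g)$ of Bowden--Hensel--Webb \cite{BHW} has a vertex for each essential simple closed curve and, when $g\geq 2$, an edge for each disjoint pair. Long--Margalit--Pham--Verberne--Yao \cite{LMPVY} identified its automorphism group with $\Homeo(S_g)$, in parallel with Ivanov's theorem for the curve graph and the mapping class group \cite{Ivanov}. One would like to use the graph to understand the subgroups of $\Homeo(S_g)$. Lattices are a basic test case. They have finite image in mapping class groups \cite{KM,FarbMasur}, while their actions by homeomorphisms are the subject of the topological Zimmer program. Bowden--Hensel--Webb pointed to this program when they introduced the graph.

By a \emph{higher-rank lattice} we mean a lattice in a connected, linear, simple Lie group of real rank at least two. It is of \emph{Hermitian type} if the associated symmetric space is Hermitian. For example, all lattices in $\SL_n(\R)$ with $n \geq 3$, cocompact or not, are higher-rank lattices, and none is of Hermitian type. Surfaces are connected throughout. Our main result is the following.

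\begin{theorem}
\label{thm:main}
Let $\Gamma$ be a higher-rank lattice and let $S$ be a closed surface with $\chi(S)<0$. Every action of $\Gamma$ on $S$ by homeomorphisms has a finite orbit. The same holds when $\chi(S)=0$, provided that $\Gamma$ is not of Hermitian type.
\end{theorem}

Ghys \cite{Ghys} and Burger--Monod \cite{BM} proved the corresponding statement for the circle. The statement fails for the two remaining closed surfaces, since $\SL_3(\Z)$ acts on the sphere and on the projective plane with no finite orbit. We in fact find enough fixed points to cut the surface into trivial pieces.

\begin{theorem}
\label{thm:support}
Let a higher-rank lattice $\Gamma$ act on $S_g$ by homeomorphisms. Assume that $g \geq 2$, or that $g=1$ and $\Gamma$ is not of Hermitian type. There is a subgroup $\Gamma_0$ of finite index such that each component of $S_g \setminus \Fix(\Gamma_0)$ is an open disk or an open annulus.
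\end{theorem}

As a consequence, the topological Zimmer problem for all of these surfaces is equivalent to a single problem about the disk.

\begin{corollary}
\label{cor:disk}
Let $\Gamma$ and $g$ be as in Theorem~\ref{thm:support}. Some finite-index subgroup of $\Gamma$ acts on $S_g$ with infinite image if and only if some finite-index subgroup of $\Gamma$ acts nontrivially on the closed disk, fixing the boundary pointwise.
\end{corollary}

These results come from a theorem about arbitrary groups acting on the torus $T^2=\R^2/\Z^2$. As in \cite{BHW}, the edges of $\FC(T^2)$ join curves that meet in at most one point. An isometry is \emph{hyperbolic} if its asymptotic translation length is positive. A \emph{height function} is the first coordinate $u : \R^2 \to \R$ of a lift of a homeomorphism of $T^2$. We write $\osc w = \sup w - \inf w$, and $\tilde f$ for a lift of $f$ to $\R^2$.

\begin{theorem}
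\label{thm:torus}
For a countable subgroup $G$ of $\Homeo_0(T^2)$ the following are equivalent.
\begin{enumerate}
\item No element of $G$ acts hyperbolically on $\FC(T^2)$.
\item There is a constant $W$ such that, for every finite set $F \subseteq G$, some height function $u$ satisfies $\osc(u \circ \tilde f - u) \leq W$ for all $f \in F$.
\end{enumerate}
\end{theorem}

The point of the second condition is that $W$ does not depend on $F$. It says that each finite subset of $G$ preserves some fibration of the torus over the circle up to a uniform error. Theorem~\ref{thm:torus} is thus a counterpart of Ivanov's theorem that an infinite group of mapping classes with no pseudo-Anosov element is reducible \cite{IvanovBook}. It also yields an alternative in higher genus.

\begin{theorem}
\label{thm:alt}
Let $g \geq 2$ and let $G$ be a countable subgroup of $\Homeo_0(S_g)$. Then $G$ has a global fixed point, or contains an element of positive topological entropy, or admits a nontrivial orientation-preserving action on $\R$.
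\end{theorem}

\p{Prior results on lattice actions} For differentiable actions on surfaces there are finiteness theorems due to Farb--Shalen \cite{FS}, Polterovich \cite{Pol}, Franks--Handel \cite{FH}, Brown--Fisher--Hurtado \cite{BFH}, and Brown--Damjanovi\'c--Zhang \cite{BDZ}. Invariant measures for smooth actions were constructed by Brown--Rodriguez Hertz--Wang \cite{BRHW}. All of these use derivatives. For homeomorphisms, dimension one is settled by the work of Witte Morris \cite{Witte}, Ghys \cite{Ghys}, and Deroin--Hurtado \cite{DH}, on which we rely. Results for homeomorphisms in higher dimensions, such as those of Bridson--Vogtmann \cite{BV}, use finite subgroups. We know of no published theorem that produces a finite orbit, or even an invariant measure, for a torsion-free higher-rank lattice acting on a closed surface by homeomorphisms.

\p{Prior results on the fine curve graph} The graph $\FC(T^2)$ is Gromov hyperbolic \cite{BHW,BHMMW}. Bowden--Hensel--Mann--Militon--Webb showed that an element of $\Homeo_0(T^2)$ is hyperbolic exactly when its rotation set has nonempty interior, and that parabolic elements exist \cite{BHMMW}. The closest antecedent of Theorem~\ref{thm:torus} is the theorem of Guih\'eneuf--Militon that a single torus homeomorphism is elliptic exactly when it has bounded deviation in a rational direction \cite{GM}. We treat groups, and we treat the elliptic and parabolic cases together. Groups containing a Thurston representative of a pseudo-Anosov class are studied in \cite{BHW2}, and Jia--Long construct actions of $\Homeo_0(S_g)$ on quasi-trees from subsurface projections \cite{JL}.

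\p{Outline of the proof of Theorem~\ref{thm:main}} By passing to an infinite cover and filling in its ends, we reduce to an action on the torus. A theorem of Haettel \cite{Haettel} shows that no element acts hyperbolically on $\FC(T^2)$. Each finite subset of $\Gamma$ therefore moves some curve a uniformly bounded distance in the graph.

This gives little control by itself, because curves that are close in the graph can differ by an arbitrary amount of twisting. To locate the twisting we consider sequences of height functions and of coordinate systems, up to bounded error. These form a graph, and the key fact is that this graph has no cycles. The argument is in the spirit of Behrstock's inequality \cite{Behrstock} and the projection complexes of \cite{BBF}. The center of a bounded orbit then supplies the height functions in Theorem~\ref{thm:torus}.

Next we take a limit of level lines of these height functions, each viewed from its highest point. The result is an invariant closed set lying in a half-plane. Limits of this kind go back to Birkhoff and are common in torus dynamics; see for instance \cite{Kocsard}. Finally, as in Calegari's work on planar groups \cite{Calegari}, the group acts on the prime ends of a complementary domain. This one-dimensional action is trivial, and so the boundary of the domain consists of fixed points.

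\p{What remains open} We do not prove that the actions in Theorem~\ref{thm:main} have finite image. By Corollary~\ref{cor:disk}, what is missing is the case of the disk. We also leave open the case of lattices of Hermitian type acting on the torus and the Klein bottle. Some hypothesis is needed there beyond rank, since an irreducible lattice in $\PSL_2(\R)\times\PSL_2(\R)$ acts on $S^1 \times S^1$ with no finite orbit.

\p{Outline of the paper} Section~\ref{sec:tree} constructs the graph of height functions and shows that it is a forest. Section~\ref{sec:groups} proves Theorem~\ref{thm:torus}. Section~\ref{sec:domains} produces fixed points on the torus, and Section~\ref{sec:pf} deduces the remaining results.

\section{A forest of height functions}
\label{sec:tree}

In this section we define a graph $\T$ and prove Proposition~\ref{prop:forest}, which says that $\T$ has no cycles. No group action is involved in the proof.

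\subsection{Height functions and markings}

A \emph{marking} is a homeomorphism $(u,u') : \R^2 \to \R^2$ that is a lift of a homeomorphism of $T^2$. The composition of a marking with an element of $\GL_2(\Z)$ is again a marking. In particular $au+bu'$ is a height function whenever $a$ and $b$ are coprime integers.

For a height function $u$ there is a surjective homomorphism $\chi_u : \Z^2 \to \Z$ with
\[
u(x+z) = u(x) + \chi_u(z) \qquad (x \in \R^2,\ z \in \Z^2).
\]
The symbol $\ker \chi_u$ always denotes the kernel in $\Z^2$. We extend $\chi_u$ to a linear form on $\R^2$. Its Euclidean norm satisfies $|\chi_u| \geq 1$, and $u-\chi_u$ is periodic, hence bounded.

The \emph{core} of $u$ is the image of the line $\{u=0\}$ in $T^2$. It is an essential simple closed curve, and its lifts are the lines $\{u=j\}$ with $j \in \Z$. By the change of coordinates principle \cite[Section 1.3]{Primer}, every essential simple closed curve is the core of some height function.

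We will twice use the following \emph{maximum principle}. Let $w$ be a height function or a nonzero linear form, and suppose that $w$ is invariant under $\ker \chi_u$. Then on each strip $\{j \leq u \leq j+1\}$ the function $w$ attains its extreme values on the boundary. Indeed, the strip is compact modulo $\ker \chi_u$, and $w$ is an open map.

\begin{lemma}
\label{lem:edge}
Let $u$ and $v$ be height functions whose cores are equal or meet in at most one point. After changing the signs of $u$ and $v$ if necessary, one of the following holds:
\begin{enumerate}
\item $\osc(u-v) \leq 4$, or
\item there is a marking $(u_1,v_1)$ with $\osc(u-u_1) \leq 4$ and $\osc(v-v_1) \leq 4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $\ker \chi_u = \ker \chi_v$, and choose signs so that $\chi_u=\chi_v$. The line $\{v=0\}$ meets at most one lift of the core of $u$. This is clear if the cores are equal or disjoint. Otherwise the points of the line that lie over the common point of the cores form one orbit of $\ker \chi_v$, and $u$ is constant on this orbit.

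So there is an integer $k$ with $|u-k|<1$ on $\{v=0\}$. By translation, $|u-k-j|<1$ on $\{v=j\}$ for each $j \in \Z$. The maximum principle gives $|u-v-k|<2$ everywhere, and the first alternative holds.

If the kernels differ, then the cores have nonzero algebraic intersection number, and so they cross at their single common point. By change of coordinates they are the cores of the two coordinates of a marking $(u_1,v_1)$. Now apply the first case to $u$ and $u_1$, and to $v$ and $v_1$.
\end{proof}

\subsection{The graph}

Fix a nonprincipal ultrafilter $\omega$ on $\N$. A statement holds for \emph{almost all} $n$ if it holds on a set belonging to $\omega$. In this section and the next, a sequence in $[0,\infty]$ is called \emph{bounded} if some real constant bounds almost all of its terms. An unbounded sequence exceeds any given constant for almost all $n$. Also, if one of finitely many alternatives holds for each $n$, then a single one of them holds for almost all $n$.

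Consider the abelian group of sequences $w=(w_n)$ of functions $\R^2 \to \R$, modulo the subgroup of those for which $\osc w_n$ is bounded. We write $[w]$ for the class of $w$. The graph $\T$ has two kinds of vertices:
\begin{itemize}
\item a \emph{curve vertex} is a pair $\pm[u]$, where $u$ is a sequence of height functions;
\item a \emph{marking vertex} is a subgroup $L = \Z[u]+\Z[u']$, where $(u,u')$ is a sequence of markings.
\end{itemize}
If $u$ and $v$ are sequences of height functions with $[u]=[v]$, then $\chi_{u_n}=\chi_{v_n}$ for almost all $n$. Thus each element of a marking vertex $L$ has an associated sequence of linear forms, defined for almost all $n$. Distinct elements of $L$ have distinct sequences, and $L \cong \Z^2$.

We join $L$ to $\pm\xi$ by an edge when $\xi$ is a primitive element of $L$. In this case $L$ is given by a sequence of markings $(u,u')$ with $[u]=\xi$. We call such a sequence \emph{adapted} to the edge.

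\begin{proposition}
\label{prop:forest}
The graph $\T$ has no cycles.
\end{proposition}

To prove this we orient the edges by means of a test curve. Let $\ell=(\ell_n)$ be a sequence of lines in $\R^2$, each a lift of an essential simple closed curve. Let $(u,u')$ be adapted to the edge between $L$ and $\pm\xi$. We say that $\ell$ \emph{runs along $\xi$ in $L$} if there are arcs $\sigma_n \subset \ell_n$ such that the oscillation of $u_n$ on $\sigma_n$ is bounded and the oscillation of $u_n'$ on $\sigma_n$ is unbounded. This depends only on the edge, since a different choice replaces $[u']$ by $\pm[u']+k[u]$ for some integer $k$.

Markings are proper maps and each $\ell_n$ leaves every compact set. So we have the following observation:
\begin{equation}
\label{eq:obs}
\text{if $u_n$ has bounded oscillation on $\ell_n$, then $\ell$ runs along $\xi$ in $L$.}
\end{equation}

\begin{lemma}
\label{lem:one direction}
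For each marking vertex $L$, there is at most one adjacent vertex $\pm\xi$ such that $\ell$ runs along $\xi$ in $L$.
\end{lemma}

\begin{proof}
Suppose that $\ell$ runs along both $\xi_1$ and $\xi_2$ in $L$, with $\xi_1 \neq \pm \xi_2$. Choose a sequence of markings giving $L$, and for each $n$ use the $n$th marking as a coordinate system. In these coordinates the deck group is still $\Z^2$. The classes $\xi_1$ and $\xi_2$ are represented by independent linear forms $\lambda_1$ and $\lambda_2$ that do not depend on $n$.

There is a constant $C>0$ with the following property. For any $R$ and almost all $n$, there are arcs $\sigma_1,\sigma_2 \subset \ell_n$, closed intervals $I_1,I_2$ of length $C$, and closed intervals $J_1,J_2$ of length $R$, with
\[
\lambda_1(\sigma_1) \subseteq I_1, \quad \lambda_2(\sigma_1) \supseteq J_1, \quad \lambda_2(\sigma_2) \subseteq I_2, \quad \lambda_1(\sigma_2) \supseteq J_2.
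\]
Let $z \in \R^2$ satisfy $I_1+\lambda_1(z) \subseteq J_2$ and $I_2 \subseteq J_1+\lambda_2(z)$. Consider the parallelogram on which $\lambda_1 \in I_1+\lambda_1(z)$ and $\lambda_2 \in I_2$. A subarc of $\sigma_1+z$ crosses it between one pair of opposite sides, and a subarc of $\sigma_2$ crosses it between the other pair. Hence $\sigma_1+z$ meets $\sigma_2$.

The vectors $z$ in question form a square of side $R-C$ in the coordinates $(\lambda_1,\lambda_2)$. For $R$ large this square contains three noncollinear points of $\Z^2$. For each of them $\ell_n+z$ meets $\ell_n$, and therefore equals $\ell_n$, because $\ell_n$ is a lift of a simple curve. So the stabilizer of $\ell_n$ in $\Z^2$ has rank two. But this stabilizer is cyclic, a contradiction.
\end{proof}

\begin{lemma}
\label{lem:one marking}
For each curve vertex $\pm\xi$, there is at most one adjacent vertex $L$ such that $\ell$ does not run along $\xi$ in $L$.
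\end{lemma}

\begin{proof}
Suppose that $L$ and $L'$ are two such vertices, with adapted sequences $(u,u')$ and $(v,v')$. We suppress the index $n$. Each statement below holds for almost all $n$, with constants independent of $n$. After adding constants to $v$ we have $|u-v| \leq C$. Let $e$ generate $\ker \chi_u = \ker \chi_v$. Changing the signs of $u'$ and $v'$ if necessary, we arrange that $\chi_{u'}(e)=\chi_{v'}(e)=1$.

By \eqref{eq:obs}, the oscillation of $u$ on $\ell$ is unbounded. So there is a number $a$, depending on $n$, and an arc $\sigma \subset \ell$ that crosses the strip
\[
\Sigma = \{ |u-a| \leq 2C+2 \}
\]
from one boundary line to the other, and otherwise lies in its interior. Both $u$ and $v$ have bounded oscillation on $\sigma$. By our assumption on $L$ and $L'$, so do $u'$ and $v'$. After adding constants we have $|u'| \leq C'$ and $|v'| \leq C'$ on $\sigma$.

For $j \in \Z$ the arc $\sigma+je$ cuts $\Sigma$ into two sides. The right side contains all points of $\Sigma$ with $u'>j+C'$, and the left side contains all points of $\Sigma$ with $u'<j-C'$.

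Let $p$ be a point with $|u(p)-a| \leq 1$. The level line of $v$ through $p$ lies in $\Sigma$. Suppose that $v'(p)>j+C'$. Then the half of this line on which $v' \geq v'(p)$ misses $\sigma+je$. This half-line contains the points $p+ke$ with $k \geq 0$, which lie on the right side for large $k$. So $p$ lies on the right side, and $u'(p) \geq j-C'$. In the same way, $v'(p)<j-C'$ implies $u'(p) \leq j+C'$. Choosing $j$ optimally, we obtain
\[
|u'-v'| \leq 2C'+1 \quad \text{on the strip } \Sigma_0=\{|u-a| \leq 1\}.
\]

Choose $z \in \Z^2$ with $\chi_u(z)=1$. Comparing two points $p$ and $p+z$ of $\Sigma_0$ shows that the integer $k=\chi_{v'}(z)-\chi_{u'}(z)$ is bounded in absolute value. We may therefore take it to be independent of $n$. The function $v'-u'-ku$ is invariant under $e$ and $z$, which generate $\Z^2$. It has bounded oscillation on $\Sigma_0$, and $\Sigma_0$ meets every $\Z^2$-orbit. Hence $[v']=[u']+k[u]$, and $L=L'$.
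\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:forest}]
Suppose that $\T$ contains an embedded cycle. Let $\pm[u]$ be a curve vertex on it, and let $\ell_n = \{u_n=0\}$. Orient the edge between $L$ and $\pm\xi$ toward $\pm\xi$ if $\ell$ runs along $\xi$ in $L$, and toward $L$ otherwise. By Lemmas~\ref{lem:one direction} and~\ref{lem:one marking}, each vertex has at most one outgoing edge. By \eqref{eq:obs}, the vertex $\pm[u]$ has none. This is impossible, since the cycle has as many edges as vertices.
\end{proof}

\section{Groups without hyperbolic elements}
\label{sec:groups}

We now use Proposition~\ref{prop:forest} to prove Theorem~\ref{thm:torus}. A sequence $h=(h_n)$ in $\Homeo_0(T^2)$ acts on $\T$ by the rule
\[
h \cdot [u] = [(u_n \circ \tilde h_n^{-1})].
\]
A different choice of lifts changes each function by a constant, so the action is well defined. It does not change the linear forms $\chi_{u_n}$, because $\tilde h_n$ commutes with $\Z^2$.

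We also need the following fact from hyperbolic geometry, which is a special case of \cite[Theorem 1.4]{BF}. For a Gromov hyperbolic graph there is a constant $D$ such that, whenever a group acts on the graph with no hyperbolic element, each finite subset of the group moves some vertex by at most $D$.

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Assume the first condition. Let $F_1 \subseteq F_2 \subseteq \cdots$ be finite symmetric sets that contain the identity and exhaust $G$. Write $F_n^k$ for the set of products of $k$ elements of $F_n$. Choose curves $\alpha_n$ with
\[
d(\alpha_n, f\alpha_n) \leq D \quad \text{for all } f \in F_n^n.
\]
Let $u_n$ be a height function with core $\alpha_n$, and let $\xi=[u]$. Let $H$ be the set of sequences $(h_n)$ for which there is a $k$ with $h_n \in F_n^k$ for all $n$. This is a group. The rest of the argument has three steps.

\medskip

\noindent \emph{Step 1: the $H$-orbit of $\pm\xi$ is bounded.} Let $h \in H$. For almost all $n$ there is a sequence of $D+1$ curves from $\alpha_n$ to $h_n\alpha_n$ in which consecutive curves are equal or adjacent in $\FC(T^2)$; here we take $D$ to be an integer. Choose height functions with these cores, beginning with $u_n$ and ending with $u_n \circ \tilde h_n^{-1}$. We obtain $D+1$ curve vertices of $\T$. By Lemma~\ref{lem:edge}, consecutive ones are equal or are adjacent to a common marking vertex. So the distance in $\T$ from $\pm\xi$ to $\pm h\cdot\xi$ is at most $2D$.

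\medskip

\noindent \emph{Step 2: $H$ fixes the class of a sequence of height functions.} By Step 1 and Proposition~\ref{prop:forest}, the group $H$ acts on a tree with a bounded orbit. It preserves the two kinds of vertices, so it does not invert any edge. Therefore it fixes a vertex.

If it fixes a marking vertex $L$, then it fixes each element of $L$, since these elements are determined by their linear forms. If it fixes a curve vertex $\pm[v]$, then it fixes $[v]$ for the same reason. In either case there is a sequence of height functions $v$ such that $\osc(v_n \circ \tilde h_n - v_n)$ is bounded for each $h \in H$.

\medskip

\noindent \emph{Step 3: the bound is uniform.} For each $n$ choose $h_n \in F_n$ to maximize $\osc(v_n \circ \tilde h_n - v_n)$. The sequence $(h_n)$ lies in $H$. So there is a constant $W$ that bounds this maximum for almost all $n$. Every finite subset of $G$ lies in $F_n$ for one of these $n$, and the second condition follows.

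\medskip

Conversely, assume the second condition, and let $f \in G$ and $k \geq 1$. Choose $u$ with $\osc(u \circ \tilde f^k - u) \leq W$. Since $u-\chi_u$ is bounded, $\chi_u$ maps the rotation set of $\tilde f^k$ into an interval of length $W$. As $|\chi_u| \geq 1$, the rotation set of $\tilde f$ lies in a strip of width $W/k$. This holds for every $k$, so the rotation set has empty interior. By \cite[Theorem 1.3]{BHMMW}, the element $f$ is not hyperbolic.
\end{proof}

\section{Fixed points on the torus}
\label{sec:domains}

In this section we turn the height functions of Theorem~\ref{thm:torus} into fixed points. Proposition~\ref{prop:many} shows that one fixed point forces many others, and Proposition~\ref{prop:one} finds a first finite orbit.

Say that two loops $a$ and $b$ in $T^2$, not necessarily simple, form a \emph{spanning pair} if their homology classes are linearly independent. We regard the plane as $S^2 \setminus \{\infty\}$.

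\subsection{Invariant sets in a half-plane}

Let $E$ be a group acting on $\R^2$ by lifts of elements of $\Homeo_0(T^2)$. Each element of $E$ commutes with $\Z^2$, and so moves points a bounded distance. We call the action \emph{level} if there are a constant $C$ and height functions $u_n$ such that
\[
\limsup_{n \to \infty} \ \sup_{x \in \R^2} \frac{|u_n(fx)-u_n(x)|}{|\chi_{u_n}|} \leq C \quad \text{for all } f \in E.
\]

\begin{lemma}
\label{lem:half-plane}
If the action of $E$ is level, then there is a nonempty closed $E$-invariant set $K \subset \R^2$ such that $K$ lies in a half-plane and $K \cup \{\infty\}$ is connected.
\end{lemma}

\begin{proof}
Put $N_n=|\chi_{u_n}|$, $\lambda_n=\chi_{u_n}/N_n$, and $\ell_n=\{u_n=0\}$. The unit linear form $\lambda_n$ attains a maximum on $\ell_n$. Adding an integer to $u_n$ translates $\ell_n$ by an element of $\Z^2$, and does not affect the hypothesis. So we may assume that the maximum is attained in $[0,1]^2$.

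Then $\lambda_n \leq 2$ on $\ell_n$. By translation, $\lambda_n \leq 2+j/N_n$ on $\{u_n=j\}$ for each $j \in \Z$. Since $N_n \geq 1$, the maximum principle gives
\begin{equation}
\label{eq:top}
\lambda_n(x) \leq 3+\frac{u_n(x)}{N_n} \quad \text{for all } x \in \R^2.
\end{equation}

Pass to a subsequence so that $\lambda_n$ converges to a unit linear form $\lambda$, and so that the circles $\ell_n \cup \{\infty\}$ converge in the Hausdorff topology on $S^2$. The limit is a continuum $K_0 \cup \{\infty\}$, and $K_0$ meets $[0,1]^2$. Let $x \in K_0$ and $f \in E$, and choose $x_n \in \ell_n$ converging to $x$. By \eqref{eq:top},
\[
\lambda(fx) = \lim_{n \to \infty} \lambda_n(fx_n) \leq 3+C.
\]
Let $K$ be the closure in $\R^2$ of the union of the sets $fK_0$. It is invariant and lies in $\{\lambda \leq 3+C\}$. The set $K \cup \{\infty\}$ is the closure of a union of continua through $\infty$, and so it is connected.
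\end{proof}

\p{Prime ends} We recall the facts that we need from Carath\'eodory's theory; see \cite{Mather} and \cite[Chapter 2]{Pommerenke}. Let $U \subset S^2$ be a simply connected domain whose complement has more than one point. Adding the circle of prime ends to $U$ gives a closed disk. Any group of orientation-preserving homeomorphisms of $S^2$ that preserves $U$ acts on this disk, preserving orientation.

A ray in $U$ that converges to a point $p \in \partial U$ also converges to a prime end. Such a prime end is called \emph{accessible}, and it determines the landing point $p$. The landing points are dense in $\partial U$. Two rays landing at $p$ give the same prime end if they can be joined by arcs of $U$ in arbitrarily small neighborhoods of $p$.

\begin{lemma}
\label{lem:line}
If the action of $E$ is level, then there are an orientation-preserving action of $E$ on $\R$, a nonempty invariant subset $A \subseteq \R$, and an equivariant map $\pi : A \to \R^2$ with the following property. For every spanning pair $a,b$, the closure of $\pi(A)$ meets the preimage of $a \cup b$.
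\end{lemma}

\begin{proof}
Let $K$ be given by Lemma~\ref{lem:half-plane}, and let $P$ be an open half-plane disjoint from $K$. Let $U$ be the component of $\R^2 \setminus K$ containing $P$. It is a complementary component of the nondegenerate continuum $K \cup \{\infty\}$, and so it is simply connected. Each $f \in E$ moves points a bounded distance, so $fP$ meets $P$, and hence $fU=U$.

Let $r(t)$ be a straight ray in $P$, perpendicular to $\partial P$. It lands at $\infty \in \partial U$. For $f \in E$ and large $t$, the segment from $r(t)$ to $fr(t)$ lies in $P$, and these segments converge to $\infty$. So $E$ fixes the prime end of $r$. The remaining prime ends form a line, on which $E$ acts preserving orientation. Let $A$ be the set of accessible prime ends whose landing points are not $\infty$, and let $\pi$ assign the landing point. The closure of $\pi(A)$ in $\R^2$ is $\partial U \cap \R^2$.

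Now let $Y$ be the preimage of $a \cup b$. Each lift of $a$ is a bi-infinite path at bounded distance from a straight line. The same is true for $b$, with a different slope. Consequently every lift of $a$ meets every lift of $b$, so $Y$ is connected. Moreover $Y$ meets every half-plane, and each point of $\R^2 \setminus Y$ is enclosed by two lifts of $a$ and two lifts of $b$. In particular all components of $\R^2 \setminus Y$ are bounded.

Since $K$ is nonempty and $K \cup \{\infty\}$ is connected, $K$ meets $Y$. So the connected set $Y$ meets both $U$ and its complement. It therefore meets $\partial U$.
\end{proof}

\subsection{Fixed points and finite orbits}

In the next two propositions, $\Gamma$ is a countable group acting on $T^2$ by homeomorphisms isotopic to the identity, and no element of $\Gamma$ acts hyperbolically on $\FC(T^2)$. We apply Theorem~\ref{thm:torus} to an increasing sequence of finite sets exhausting the image of $\Gamma$. This gives a constant $W$ and height functions $u_n$ such that, for every lift $f$ of an element of $\Gamma$,
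\begin{equation}
\label{eq:W}
\osc(u_n \circ f - u_n) \leq W \quad \text{for all sufficiently large } n.
\end{equation}

\begin{proposition}
\label{prop:many}
Suppose that $\Gamma$ fixes a point of $T^2$, and that every orientation-preserving action of $\Gamma$ on $\R$ is trivial. Then for every spanning pair $a,b$, the set $a \cup b$ contains a fixed point of $\Gamma$.
\end{proposition}

\begin{proof}
Let $o \in \R^2$ lie over a fixed point. The lifts that fix $o$ give an action of $\Gamma$ on $\R^2$. For such a lift $f$, the function $u_n \circ f - u_n$ vanishes at $o$. By \eqref{eq:W} it is bounded in absolute value by $W$ for large $n$, so the action is level. The action on $\R$ provided by Lemma~\ref{lem:line} is trivial. Hence $\Gamma$ fixes each point of $\pi(A)$, and each point of its closure.
\end{proof}

Without a fixed point we must choose the lifts in another way. This is the only place where bounded cohomology enters.

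\begin{proposition}
\label{prop:one}
Suppose that $\Gamma$ has finite abelianization and that $H^2_b(\Gamma;\R)=0$. Suppose also that, for each finite-index subgroup of $\Gamma$, all orientation-preserving actions on $\R$ are trivial and all actions on $S^1$ have finite image. Then $\Gamma$ has a finite orbit in $T^2$.
\end{proposition}

\begin{proof}
Let $\widetilde\Gamma$ be the group of pairs consisting of an element of $\Gamma$ and a lift of its action to $\R^2$. It is a central extension of $\Gamma$ by $\Z^2$. We first find a large subgroup of $\widetilde\Gamma$ whose action is level, and then apply Lemma~\ref{lem:line}.

\medskip

\noindent \emph{Step 1.} Put $N_n=|\chi_{u_n}|$, and for $f \in \widetilde\Gamma$ put $\phi_n(f)=(u_n(f0)-u_n(0))/N_n$. By \eqref{eq:W}, for large $n$ we have
\begin{equation}
\label{eq:phi}
|u_n(fx)-u_n(x)-N_n\phi_n(f)| \leq W \quad \text{for all } x \in \R^2.
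\end{equation}
Sum this over $k$ consecutive points of an $f$-orbit, divide by $kN_n$, and let $k \to \infty$. Since $u_n-\chi_{u_n}$ is bounded, we obtain $|\phi_n(f)| \leq W+\sup_x |fx-x|$. So, after passing to a subsequence, $\phi_n$ converges pointwise to a function $\phi : \widetilde\Gamma \to \R$, and $\chi_{u_n}/N_n$ converges to a unit linear form $\lambda$.

We have $\phi(zf)=\lambda(z)+\phi(f)$ for $z \in \Z^2$. By \eqref{eq:phi}, the coboundary $\phi(fh)-\phi(f)-\phi(h)$ is bounded in absolute value by $W$. It descends to a bounded cocycle on $\Gamma$. As $H^2_b(\Gamma;\R)=0$, there is a bounded function $\beta$ on $\Gamma$ such that $\rho=\phi-\beta$ is a homomorphism $\widetilde\Gamma \to \R$. Its restriction to $\Z^2$ is $\lambda$.

The induced homomorphism $\Gamma \to \R/\lambda(\Z^2)$ has finite image. So $E=\ker \rho$ maps onto a finite-index subgroup $\Gamma_0$ of $\Gamma$. The kernel of $E \to \Gamma_0$ is $\Z^2 \cap \ker\lambda$, which is trivial or infinite cyclic. On $E$ we have $|\phi| \leq \sup|\beta|$. By \eqref{eq:phi}, the action of $E$ is level, with $C=W+\sup|\beta|$.

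\medskip

\noindent \emph{Step 2.} Take the action on $\R$ and the map $\pi : A \to \R^2$ from Lemma~\ref{lem:line}, and choose $t \in A$. If $E \cong \Gamma_0$, then $E$ acts trivially on $\R$ and fixes $\pi(t)$, so we are done.

Otherwise let the translation $e$ generate the kernel of $E \to \Gamma_0$. It moves $\pi(t)$, and so it moves $t$. Let $Z$ be the fixed set of $e$ in $\R$. Since $e$ is central, $\Gamma_0$ acts on the closed set $Z$, preserving its order. This action extends to $\R$, affinely across the bounded gaps and by the identity on any unbounded ones. It is therefore trivial.

It follows that $E$ preserves the component $I$ of $\R \setminus Z$ that contains $t$. So $\Gamma_0$ acts on the circle $I/\langle e\rangle$, necessarily with finite image. Thus the $E$-orbit of $\pi(t)$ is a finite union of $\langle e \rangle$-orbits, and its image in $T^2$ is finite.
\end{proof}

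\section{Actions on closed surfaces}
\label{sec:pf}

To prove the remaining theorems we need a way to pass from a general surface to the torus. The next lemma provides it. We say that a group acting on a surface $X$ acts \emph{trivially on $\pi_1(X)$} if each of its elements induces an inner automorphism.

\begin{lemma}
\label{lem:cover}
Let a group $\Gamma$ act on an orientable surface $X$ without boundary, trivially on $\pi_1(X)$. Let $V \subseteq X$ be a connected open set such that the image of $\pi_1(V)$ in $\pi_1(X)$ is nonabelian. Then there is a covering $q : X' \to X$ with the following properties:
\begin{enumerate}
\item $X'$ is the complement in $T^2$ of a nonempty finite set;
\item the action lifts to $X'$ and extends to an action on $T^2$ that fixes this finite set pointwise and consists of homeomorphisms isotopic to the identity;
\item $q^{-1}(V)$ contains a spanning pair.
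\end{enumerate}
\end{lemma}

\begin{proof}
The group $\pi_1(X)$ is nonabelian, and it is either free or a closed surface group. So it has trivial center, and any two of its elements that do not commute generate a free group of rank two.

Each element of $\Gamma$ has a unique lift to the universal cover that commutes with the deck group. These lifts form an action of $\Gamma$. It descends to every connected cover $X'$ of $X$, and is trivial on $\pi_1(X')$.

Choose a free subgroup of rank two in the image of $\pi_1(V)$. The corresponding cover is a once-punctured torus or a thrice-punctured sphere. In the first case call it $X'$. In the second case let $X'$ be its cyclic cover of degree three in which each oriented peripheral loop maps to $1 \in \Z/3$. This is a thrice-punctured torus.

The action on $X'$ extends to the end compactification $T^2$. Since it is trivial on $\pi_1(X')$, it fixes each puncture and is trivial on $H_1(T^2;\Z)$. So it consists of homeomorphisms isotopic to the identity. Finally, each element of $\pi_1(X')$ is represented by a lift of a loop in $V$, and $\pi_1(X')$ maps onto $H_1(T^2;\Z)$. This gives the spanning pair.
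\end{proof}

\p{Properties of lattices} A finite-index subgroup of a higher-rank lattice is again a higher-rank lattice. We use the following known facts about any such lattice $\Gamma$.
\begin{enumerate}
\item[(L1)] In an isometric action of $\Gamma$ on a Gromov hyperbolic graph, no element is hyperbolic (Haettel \cite[Theorem A]{Haettel}).
\item[(L2)] Every orientation-preserving action of $\Gamma$ on $\R$ is trivial, and every action on $S^1$ has finite image (Deroin--Hurtado \cite{DH}, building on \cite{Ghys}). In $\Q$-rank at least two, and so for finite-index subgroups of $\SL_n(\Z)$ with $n \geq 3$, this is due to Witte Morris \cite{Witte}.
\item[(L3)] The abelianization of $\Gamma$ is finite, by Kazhdan's theorem. Every homomorphism from $\Gamma$ to the mapping class group of a closed orientable surface has finite image \cite{KM,FarbMasur}.
\item[(L4)] If $\Gamma$ is not of Hermitian type, then $H^2_b(\Gamma;\R)=0$ (Burger--Monod \cite{BM}; see \cite[Theorem 1.4]{MS} for arbitrary lattices).
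\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Write $S=S_g$. By (L3), a finite-index subgroup $\Gamma_0$ acts by homeomorphisms isotopic to the identity. If $g=1$, then Proposition~\ref{prop:one} applies by (L1)--(L4), and we shrink $\Gamma_0$ so that it has a fixed point.

Let $F=\Fix(\Gamma_0)$, and let $V$ be a component of $S \setminus F$. Suppose that $V$ is neither a disk nor an annulus. It is not a torus, by our choice of $\Gamma_0$, and so $\pi_1(V)$ is nonabelian. We will find a fixed point in $V$, which is a contradiction.

\medskip

\noindent \emph{Step 1: there is a finite set $P \subseteq F$ such that $\pi_1(V)$ has nonabelian image in $\pi_1(S \setminus P)$.} If $V=S$, take $P$ to be empty. Otherwise choose a compact connected subsurface $Y \subset V$ whose fundamental group is nonabelian and injects into $\pi_1(V)$. Each component of $S \setminus Y$ that is a disk contains a point of $F$, since otherwise its boundary would be null-homotopic in $V$. Let $P$ consist of one such point from each of these disks. No complementary component of $Y$ in $S \setminus P$ is a disk, and so $\pi_1(Y)$ injects into $\pi_1(S \setminus P)$.

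\medskip

\noindent \emph{Step 2: $\Gamma_0$ acts trivially on $\pi_1(S \setminus P)$.} We show that $\Gamma_0$ has trivial image in the mapping class group of $S$ with marked points $P$, adding the points one at a time. With no marked points this holds by the choice of $\Gamma_0$.

By the Birman exact sequence \cite[Section 4.2]{Primer}, the kernel of the map that forgets one marked point is a free group or a closed orientable surface group, or is trivial in the case of the first point on the torus. Each of these groups acts faithfully on $\R$, preserving orientation. By (L2), every homomorphism from $\Gamma_0$ to such a group is trivial. This completes the induction.

\medskip

\noindent \emph{Step 3: $V$ contains a fixed point.} Apply Lemma~\ref{lem:cover} to $\Gamma_0$, the surface $X=S \setminus P$, and the open set $V$. The resulting action on $T^2$ has a fixed point. By (L1) and (L2), Proposition~\ref{prop:many} applies to it. So the spanning pair in $q^{-1}(V)$ contains a fixed point, whose image under $q$ is a fixed point in $V$.
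\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $S$ is orientable, let $\Gamma_0$ be given by Theorem~\ref{thm:support}. Since $S$ is not a disk or an annulus, $\Fix(\Gamma_0)$ is nonempty, and each of its points has a finite $\Gamma$-orbit.

If $S$ is nonorientable, then the orientation-preserving lifts define an action of $\Gamma$ on the orientation double cover. The Euler characteristic of the cover is $2\chi(S)$, so there is a finite orbit in the cover. It projects to a finite orbit in $S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disk}]
An action on the disk that fixes the boundary extends by the identity to an action on $S_g$. If it is nontrivial then its image is infinite. Indeed, by Ker\'ekj\'art\'o's theorem, a nontrivial periodic orientation-preserving homeomorphism of a closed surface has only finitely many fixed points.

Conversely, suppose that a finite-index subgroup acts on $S=S_g$ with infinite image. Take $\Gamma_0$ from Theorem~\ref{thm:support}, preserving orientation, and let $V$ be a component of $S \setminus \Fix(\Gamma_0)$. Brown--Kister \cite{BK} proved that an orientation-preserving homeomorphism of $S$ preserves each component of the complement of its fixed set. For $f \in \Gamma_0$, either $f$ is the identity on $V$, or $V$ contains such a component. So $\Gamma_0$ preserves $V$.

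The action on $V$ is nontrivial, and it extends by the identity across the infinite set $S \setminus V$. By Ker\'ekj\'art\'o's theorem again, it has infinite image.

Consider the cover of $S$ that corresponds to the image of $\pi_1(V)$. It has infinite degree and is a plane or an annulus. The set $V$ lifts homeomorphically to an open set $V'$, and the action of $\Gamma_0$ lifts to one that preserves $V'$. Add the ends of the cover to obtain a sphere. The set $S^2 \setminus V'$ has at most two components. It is infinite, because $V'$ projects injectively to $S$, and so some component $C$ is not a point.

A subgroup of index at most two preserves the simply connected domain $S^2 \setminus C$, and so acts on its prime end compactification. By (L2), a further finite-index subgroup fixes the boundary circle of this disk pointwise. That subgroup still acts nontrivially on $V'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alt}]
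Suppose that every orientation-preserving action of $G$ on $\R$ is trivial. Apply Lemma~\ref{lem:cover} with $X=V=S_g$. If no element acts hyperbolically on $\FC(T^2)$, then Proposition~\ref{prop:many} gives a fixed point in $X'$, and hence one in $S_g$.

Otherwise some $f \in G$ acts on $T^2$ with a rotation set that has nonempty interior \cite[Theorem 1.3]{BHMMW}. By a theorem of Llibre--MacKay \cite{LM}, this torus homeomorphism has positive topological entropy. The variational principle gives an ergodic invariant probability measure of positive entropy, which must be carried by $X'$. The map $q$ has countable fibers, so the image of this measure in $S_g$ has the same entropy. Thus $f$ has positive topological entropy on $S_g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Behrstock} J.~Behrstock, Asymptotic geometry of the mapping class group and Teichm\"uller space, \emph{Geom. Topol.} 10 (2006).

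\bibitem{BBF} M.~Bestvina, K.~Bromberg, and K.~Fujiwara, Constructing group actions on quasi-trees and applications to mapping class groups, \emph{Publ. Math. IH\'ES} 122 (2015).

\bibitem{BHMMW} J.~Bowden, S.~Hensel, K.~Mann, E.~Militon, and R.~Webb, Rotation sets and actions on curves, \emph{Adv. Math.} 408 (2022).

\bibitem{BHW} J.~Bowden, S.~Hensel, and R.~Webb, Quasi-morphisms on surface diffeomorphism groups, \emph{J. Amer. Math. Soc.} 35 (2022).

\bibitem{BHW2} J.~Bowden, S.~Hensel, and R.~Webb, Towards the boundary of the fine curve graph, arXiv:2402.18948.

\bibitem{BF} E.~Breuillard and K.~Fujiwara, On the joint spectral radius for isometries of non-positively curved spaces and uniform growth, \emph{Ann. Inst. Fourier} 71 (2021).

\bibitem{BV} M.~Bridson and K.~Vogtmann, Actions of automorphism groups of free groups on homology spheres and acyclic manifolds, \emph{Comment. Math. Helv.} 86 (2011).

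\bibitem{BDZ} A.~Brown, D.~Damjanovi\'c, and Z.~Zhang, $C^1$ actions on manifolds by lattices in Lie groups, \emph{Compos. Math.} 158 (2022).

\bibitem{BFH} A.~Brown, D.~Fisher, and S.~Hurtado, Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T), \emph{Ann. of Math.} 196 (2022).

\bibitem{BRHW} A.~Brown, F.~Rodriguez Hertz, and Z.~Wang, Invariant measures and measurable projective factors for actions of higher-rank lattices on manifolds, \emph{Ann. of Math.} 196 (2022).

\bibitem{BK} M.~Brown and J.~Kister, Invariance of complementary domains of a fixed point set, \emph{Proc. Amer. Math. Soc.} 91 (1984).

\bibitem{BM} M.~Burger and N.~Monod, Bounded cohomology of lattices in higher rank Lie groups, \emph{J. Eur. Math. Soc.} 1 (1999).

\bibitem{Calegari} D.~Calegari, Circular groups, planar groups, and the Euler class, \emph{Geom. Topol. Monogr.} 7 (2004).

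\bibitem{DH} B.~Deroin and S.~Hurtado, Non left-orderability of lattices in higher rank semi-simple Lie groups, arXiv:2008.10687.

\bibitem{Primer} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem{FarbMasur} B.~Farb and H.~Masur, Superrigidity and mapping class groups, \emph{Topology} 37 (1998).

\bibitem{FS} B.~Farb and P.~Shalen, Real-analytic actions of lattices, \emph{Invent. Math.} 135 (1999).

\bibitem{FH} J.~Franks and M.~Handel, Area preserving group actions on surfaces, \emph{Geom. Topol.} 7 (2003).

\bibitem{Ghys} \'E.~Ghys, Actions de r\'eseaux sur le cercle, \emph{Invent. Math.} 137 (1999).

\bibitem{GM} P.-A.~Guih\'eneuf and E.~Militon, Parabolic isometries of the fine curve graph of the torus, \emph{Proc. Amer. Math. Soc.} 152 (2024).

\bibitem{Haettel} T.~Haettel, Hyperbolic rigidity of higher rank lattices, with an appendix by V.~Guirardel and C.~Horbez, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 53 (2020).

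\bibitem{IvanovBook} N.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, American Mathematical Society, 1992.

\bibitem{Ivanov} N.~Ivanov, Automorphisms of complexes of curves and of Teichm\"uller spaces, \emph{Internat. Math. Res. Notices} (1997).

\bibitem{JL} Y.~Jia and Y.~Long, Fine projection complex and subsurface homeomorphisms with positive stable commutator length, arXiv:2604.12974.

\bibitem{KM} V.~Kaimanovich and H.~Masur, The Poisson boundary of the mapping class group, \emph{Invent. Math.} 125 (1996).

\bibitem{Kocsard} A.~Kocsard, On the dynamics of minimal homeomorphisms of $\mathbb{T}^2$ which are not pseudo-rotations, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 54 (2021).

\bibitem{LM} J.~Llibre and R.~MacKay, Rotation vectors and entropy for homeomorphisms of the torus isotopic to the identity, \emph{Ergodic Theory Dynam. Systems} 11 (1991).

\bibitem{LMPVY} A.~Long, D.~Margalit, A.~Pham, Y.~Verberne, and C.~Yao, Automorphisms of the fine curve graph, arXiv:2108.04872.

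\bibitem{Mather} J.~Mather, Topological proofs of some purely topological consequences of Carath\'eodory's theory of prime ends, in \emph{Selected studies}, North-Holland, 1982.

\bibitem{MS} N.~Monod and Y.~Shalom, Cocycle superrigidity and bounded cohomology for negatively curved spaces, \emph{J. Differential Geom.} 67 (2004).

\bibitem{Pol} L.~Polterovich, Growth of maps, distortion in groups and symplectic geometry, \emph{Invent. Math.} 150 (2002).

\bibitem{Pommerenke} Ch.~Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{Witte} D.~Witte, Arithmetic groups of higher $\Q$-rank cannot act on $1$-manifolds, \emph{Proc. Amer. Math. Soc.} 122 (1994).

\end{thebibliography}

\end{document}
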